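\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}[remark]{Example}

\begin{document}
\title{Sharp concentration for independent random variables\\ with arbitrary tails}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to absolute constants, the concentration function of any finite product of metric probability spaces, with no assumption on tails or regularity. Below an absolute probability level, sublevel sets of sums of one-coordinate functions are extremal up to an absolute factor in the size of the enlargement. For $n$ copies of a real random variable, the answer is explicit in terms of the quantile function.
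\end{abstract}

\section{Introduction}
This paper is concerned with the dependence on the dimension in concentration inequalities for product measures. Given a probability measure $\mu$ on $\R$, one looks for the least $h_n(\eps)$ such that every function on $\R^n$ which is $1$-Lipschitz for the Euclidean distance exceeds its median by more than $h_n(\eps)$ with $\mu^n$-probability at most $\eps$. The dimension free case is well understood. Talagrand \cite{tal91} noticed that it requires exponential tails. Gozlan, Roberto and Samson \cite{grs} proved that it is equivalent to a Poincar\'e inequality, and Gozlan \cite{goz09} characterized the Gaussian rate by a transport-entropy inequality.

For heavier tails, Barthe, Cattiaux and Roberto \cite{bcr} used the weak Poincar\'e inequality of R\"ockner and Wang \cite{rw},
$$\mathbf{Var}_\mu(f)\le \beta(s)\int|\nabla f|^2d\mu+s\,\mathbf{Osc}(f)^2,\qquad s>0.$$
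Their main theorem gives $h_n(\eps)\le C\sqrt{\beta(c\eps/n)}\,\log(1/\eps)$ for small $\eps$, which for power laws is off by a logarithm. Cattiaux, Gozlan, Guillin and Roberto \cite{cggr} then proved isoperimetric inequalities with the optimal dependence on $n$ for a class of regular heavy-tailed laws, and Feng \cite{feng} found the order of the largest variance of a Lipschitz function of Pareto variables. Tails are not the only obstruction. For bounded spaces Ozawa and Shioya \cite{os} obtained the bound $n^{1/4}$, which is attained by discrete spaces. Very recently Shioya \cite{shioya} found the order of growth for densities on $[0,1]$ with one zero of power type. This is a special case of a problem, recalled in his introduction, which asks for it for a general density. For general spaces, sharp exponents are known when the space is fixed and $n\to\infty$, in the moderate and large deviation regimes: see Alon, Boppana and Spencer \cite{abs} for $\ell_1$ powers of a finite space, and Yu \cite{yu} for Polish spaces. Sums of functions of one coordinate already provide the extremal sets in \cite{abs}.

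\medskip
These results are either restricted to a class of laws or asymptotic. We give matching upper and lower bounds for all product measures, all $n$ and all radii. Let $\alpha$ be the concentration function of the product, and $\alpha^*$ its restriction to sets of the form $\{\sum g_i(x_i)\le u\}$. In Section~2 we define a quantity $\Psi$ in terms of the separate factors, and in Section~3 we prove that
$$C^{-1}\alpha(Cr)\le \Psi(r)\le 6\,\alpha^*(r)\le 6\,\alpha(r),\qquad r>0,$$
with an absolute constant $C$. So, up to constants, the bound by $\Psi$ is at least as good as any valid concentration inequality, including the one of \cite{bcr}. Section~4 removes the loss in probability from the comparison of $\alpha$ with $\alpha^*$: for an absolute $\eps_0>0$,
$$\alpha(Cr)\le\alpha^*(r)\qquad\text{whenever }\alpha^*(r)\le\eps_0.$$
Some restriction on the level is necessary here. Section~5 gives a formula for $h_n(\eps)$ which is valid for every measure on the real line. The last section applies it to the laws considered in \cite{bcr}, to discrete power laws, and to the problem on $[0,1]$. Our constants are large and we have not tried to optimize them.

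The form of $\Psi$, a term for one large jump plus a term for truncated variables, is modelled on the tail estimate of Hitczenko and Montgomery-Smith \cite{hms} for sums of real variables. The upper bound uses Marton's coupling \cite{marton}, and the lower bound is a change of measure in the spirit of \cite{goz09,grs}. The main new steps are Lemma~\ref{lem:key}, which reroutes the long moves of a transport plan, and the decomposition in Section~4.

\medskip
Throughout, $(X_i,d_i)$, $1\le i\le n$, are complete separable metric spaces with Borel probability measures $\mu_i$, and $p\in[1,\infty)$. We equip $X=\prod X_i$ with
$$d(x,y)=\Big(\sum_i d_i(x_i,y_i)^p\Big)^{1/p},\qquad P=\mu_1\otimes\cdots\otimes\mu_n.$$
Absolute constants do not depend on $p$. All sets are Borel, and $A_r=\{x;\ d(x,A)<r\}$, with $\emptyset_r=\emptyset$. A \emph{half-space} is a set $\{x;\ \sum g_i(x_i)\le u\}$ with bounded Borel functions $g_i$. Intersecting a half-space with a product set $\prod A_i$ gives a half-space: add a large multiple of $\mathbf 1_{A_i^c}$ to $g_i$. In particular product sets are half-spaces. For $r>0$ we put
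$$\alpha(r)=\sup\{1-P(A_r);\ P(A)\ge1/2\},$$
and $\alpha^*(r)$ is the same supremum over half-spaces only. Equivalently, $\alpha(r)$ is the best bound on $P(F\ge m+r)$ for $1$-Lipschitz functions $F$ with median $m$. Finally $h(\eps)=\inf\{r>0;\ \alpha(r)\le\eps\}$, and $h^*(\eps)$ is defined likewise from $\alpha^*$.

\section{A transport-entropy criterion}
A point can be far from a large set because one of its coordinates is exceptional, or because many of them are biased. In this section we attach a quantity to each mechanism and show that half-spaces detect both. The first quantity is
$$J(r)=\sup\Big\{\sum_i\mu_i(S_i);\ S_i\subset X_i,\ \sum_i\mu_i((S_i)_r)\le\frac12\Big\}.$$
It encodes the test on product sets used in \cite{tal91,bh,bcr}.

For the second one, consider on each factor the truncated cost
$$c_r(x,y)=\min\big(1,d_i(x,y)/r\big)^p.$$
Let $T_r(\nu,\mu)$ be the minimum of $\int c_r\,d\pi$ over couplings $\pi$ of $\nu$ and $\mu$. For $x,y\in X$,
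\begin{equation}\label{eq:dist}
d(x,y)\ge r\iff \sum_i c_r(x_i,y_i)\ge1.
\end{equation}
The longest step of a chain $z_0,\dots,z_k$ in $X_i$ has length at least $d_i(z_0,z_k)/k$. With the gluing of couplings, this gives
\begin{equation}\label{eq:tri}
c_{kr}(z_0,z_k)\le\sum_{j=1}^k c_r(z_{j-1},z_j),\qquad
T_{kr}(\nu_0,\nu_k)\le\sum_{j=1}^kT_r(\nu_{j-1},\nu_j).
\end{equation}
Let $H$ denote relative entropy. For $\lambda>0$, let $a_\mu(r,\lambda)\in[0,1]$ be the least number $a$ such that all probability measures $\nu$ satisfy
\begin{equation}\label{eq:T}
T_r(\nu,\mu)\le\frac{H(\nu|\mu)}{\lambda}+a.
\end{equation}
Defective inequalities of this form appear for instance in \cite{austin}. By Kantorovich duality \cite[Chapter 1]{vil03}, $T_r(\nu,\mu)$ is the supremum of $\int f\,d\nu-\int g\,d\mu$ over \emph{dual pairs}, that is, continuous $f,g$ with values in $[0,1]$ and $f(x)-g(y)\le c_r(x,y)$. Hence, as in Bobkov and G\"otze \cite{bg},
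$$a_\mu(r,\lambda)=\sup_{(f,g)}\Big(\frac1\lambda\log\int e^{\lambda f}d\mu-\int g\,d\mu\Big).$$
The optimal $\nu$ for a given pair is proportional to $e^{\lambda f}\mu$, so it is enough to check \eqref{eq:T} for bounded densities. We set
$$\Lambda(r)=\sup\Big\{\lambda>0;\ \sum_ia_{\mu_i}(r,\lambda)\le8\Big\},\qquad
\Psi(r)=J(r)+e^{-18\Lambda(r)}.$$
Pinsker's inequality gives $a_\mu(r,\lambda)\le\lambda/8$, so $\Lambda(r)\in(0,+\infty]$. Note that $a_\mu$ is non-decreasing in $\lambda$, and that $a_\mu$, $J$ and $\Psi$ are non-increasing in $r$.

\begin{theorem}\label{th:low}
For every $r>0$ one has $J(r)\le\frac43\alpha^*(r)$ and $e^{-18\Lambda(r)}\le4\alpha^*(r)$. More precisely, for every $\lambda>\Lambda(r)$ there are half-spaces $A$ and $\tilde A\supset A_{r/2}$, and a set $B$, such that
$$P(A)\ge\frac12,\qquad P(B)\ge\frac14e^{-18\lambda},\qquad d(A,B)\ge r,\qquad d(\tilde A,B)\ge\frac r2.$$
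\end{theorem}

\begin{proof}
Let $(S_i)$ be as in the definition of $J(r)$, and $s=\sum\mu_i(S_i)\le1/2$. The half-space $\prod((S_i)_r)^c$ has measure at least $1/2$ and its $r$-enlargement lies in $\prod S_i^c$. Thus $\alpha^*(r)\ge1-e^{-s}\ge3s/4$.

For the rest we need the following fact. If $Z$ is a sum of independent variables, each with values in an interval of length one, then
\begin{equation}\label{eq:med}
\Pr(Z\le\E Z+3)\ge1/2.
\end{equation}
Let $\sigma^2$ be the variance of $Z$. When $\sigma\le3$, \eqref{eq:med} follows from Cantelli's inequality. When $\sigma>3$ we use the Berry--Esseen theorem for non-identical summands, which holds with constant less than $1$ \cite{beek}. The centered third absolute moments add up to at most $\sigma^2$. So, with $\Phi$ the normal distribution function, the probability is at least
$$\Phi(3/\sigma)-\frac1\sigma\ge\frac12+\frac{3(\Phi(1)-1/2)-1}{\sigma}\ge\frac12.$$

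Let $\lambda>\Lambda(r)$. There are measures $\nu_i$ and dual pairs $(f_i,g_i)$ such that the numbers $t_i=\int f_i\,d\nu_i-\int g_i\,d\mu_i\le1$ satisfy $\sum(t_i-H(\nu_i|\mu_i)/\lambda)>8$. Among the indices which contribute positively, choose a set $I$ with $8<\sum_It_i\le9$. Let $Q$ be the product of the $\nu_i$, $i\in I$, and of the $\mu_i$, $i\notin I$. Then $H(Q|P)\le9\lambda$. Put
$$u=3+\sum_I\int g_i\,d\mu_i,\quad A=\Big\{\sum_Ig_i(x_i)\le u\Big\},\quad B=\Big\{\sum_If_i(x_i)\ge u+2\Big\}.$$
The mean of $\sum_If_i$ under $Q$ exceeds $u+5$. So \eqref{eq:med} gives $P(A)\ge1/2$ and $Q(B)\ge1/2$. The bound on $P(B)$ follows from
$$H(Q|P)\ge Q(B)\log\frac1{P(B)}-\log2,$$
and $d(A,B)\ge r$ follows from \eqref{eq:dist}.

Finally let $\tilde g_i(z)=\inf_y(g_i(y)+c_{r/2}(z,y))$ and $\tilde A=\{\sum_I\tilde g_i(x_i)\le u+1\}$. By \eqref{eq:dist}, $\tilde A\supset A_{r/2}$. By \eqref{eq:tri}, $f_i(x)-\tilde g_i(z)\le c_{r/2}(x,z)$, whence $d(\tilde A,B)\ge r/2$.
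\end{proof}

\section{Tensorisation}
Inequality \eqref{eq:T} tensorises, but the truncated cost does not see how far the long moves go. We use $J$ to replace them with short ones. For $D>0$ put
$$b_\mu(r,D)=\sup_S\big(\min(1,D\mu(S))-2\mu(S_r)\big)\ge0.$$

\begin{lemma}\label{lem:J}
Let $K>0$ satisfy $KJ(r)<1/4$. If $\mu_i((S_i)_r)\le\min(1/2,K\mu_i(S_i))$ for all $i$, then $\sum\mu_i(S_i)\le J(r)$. Consequently, if $DJ(r)<1/2$ then $\sum b_{\mu_i}(r,D)\le DJ(r)$.
\end{lemma}

\begin{proof}
It is enough to show that $\sum\mu_i((S_i)_r)\le1/2$. Otherwise, since all terms are at most $1/2$, some subfamily has its sum in $[1/4,1/2]$. The definition of $J$, applied to this subfamily, gives $1/4\le KJ(r)$, a contradiction. For the last claim, a set giving a positive value in the definition of $b_{\mu_i}(r,D)$ satisfies the hypothesis with $K=D/2$, and so does the empty set.
\end{proof}

\begin{lemma}\label{lem:key}
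Let $\mu$ be a probability measure on a complete separable metric space $(Y,d)$, and write $a=a_\mu(r,\lambda)$, $b=b_\mu(r,D)$. For every probability measure $\nu\le D\mu$ and every $K\ge1$,
$$T_{3Kr}(\nu,\mu)\le\Big(\frac2K+\frac3\lambda\Big)\Big(\frac{H(\nu|\mu)}\lambda+a\Big)+a+b.$$
\end{lemma}

\begin{proof}
Let $\pi$ be optimal for $T=T_r(\nu,\mu)$. Let $\sigma\le\nu$ and $\tau\le\mu$ be the marginals of its restriction to $\{d\ge r\}$. Their common mass $s$ is at most $T$. We go from $\nu$ to $\mu$ in three steps.

First we perform the short moves of $\pi$ and leave $\sigma$ in place. This leads to $\nu_1=\mu-\tau+\sigma$, and $T_{Kr}(\nu,\nu_1)\le T/K$.

Next we spread $\sigma$ out. Strassen's theorem \cite[Theorem 1.27]{vil03} asserts that, given two measures $m_1,m_2$ of equal finite mass and a closed relation $\mathcal R$, the least mass that a coupling puts outside $\mathcal R$ is the supremum over closed sets $S$ of $m_1(S)-m_2(\mathcal R(S))$. Add an isolated point $*$ to $Y$ and take
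$$m_1=\sigma+(2-s)\delta_*,\qquad m_2=2\mu,\qquad \mathcal R=\{d\le r\}\cup(\{*\}\times Y).$$
Sets containing $*$ contribute at most $0$. The other sets contribute at most $b$, because $\sigma(S)\le\min(1,D\mu(S))$. Restricting to $Y\times Y$, we get a measure $\sigma'\le2\mu$ of mass $s$ and a coupling of $\sigma$ and $\sigma'$ with mass at most $b$ on $\{d>r\}$. So $\nu_2=\mu-\tau+\sigma'$ satisfies $T_{Kr}(\nu_1,\nu_2)\le s/K+b$.

The densities of $\sigma'$ and $\tau$ with respect to $\mu$ are at most $2$ and $1$. Hence
$$H(\nu_2|\mu)\le\int\Big(\frac{d\sigma'}{d\mu}-\frac{d\tau}{d\mu}\Big)^2d\mu\le3s,$$
and \eqref{eq:T} gives $T_{Kr}(\nu_2,\mu)\le T_r(\nu_2,\mu)\le3s/\lambda+a$. We add the three estimates by \eqref{eq:tri} and use $s\le T\le H(\nu|\mu)/\lambda+a$.
\end{proof}

\begin{theorem}\label{th:up}
For every $M\ge1$ there is $C_M\ge1$, depending only on $M$, with the following property. If $\sum_ia_{\mu_i}(r,\lambda)\le M$, then
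$$\alpha(C_Mr)\le C_M\big(J(r)+e^{-M\lambda}\big).$$
\end{theorem}

\begin{proof}
We may assume that $\lambda\ge48(M+1)$, as otherwise the claim is trivial for large $C_M$. Write $a_i=a_{\mu_i}(r,\lambda)$ and
$$K=32(M+1),\qquad R=3Kr,\qquad\eps=128J(r)+e^{-M\lambda},\qquad D=16/\eps.$$
Then $2/K+3/\lambda\le1/(8(M+1))$, and $\sum b_{\mu_i}(r,D)\le1/8$ by Lemma~\ref{lem:J}.

Assume first that $\sum a_i\le1/8$. We claim that $\alpha(R)\le\eps$. Given sets with $P(A)\ge1/2$ and $P(B)\ge\eps$, we have to show that $d(A,B)<R$. Let $Q=P(\cdot|B)$ and $Z_i(x)=P(B|x_1,\dots,x_i)$. Under $Q$, the conditional law of $x_i$ given the preceding coordinates is $Q_i=(Z_i/Z_{i-1})\mu_i$. Thus $Q_i\le D\mu_i$ when $Z_{i-1}\ge1/D$. Let $G=\{\min_iZ_i\ge1/D\}$. Stopping the martingale $(Z_i)$ when it first falls below $1/D$ shows that $P(B\setminus G)\le1/D$. Hence $Q(G^c)\le1/16$.

Following Marton, we build random points $\xi,\zeta$ one coordinate at a time. Given the past, $(\xi_i,\zeta_i)$ is an optimal coupling for $T_R(Q_i,\mu_i)$, where $Q_i$ is evaluated at $\xi_1,\dots,\xi_{i-1}$. Such couplings can be chosen measurably \cite[Corollary 5.22]{vil09}. Then $\xi$ has law $Q$, $\zeta$ has law $P$, and
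$$\sum_i\E H(Q_i|\mu_i)=H(Q|P)=\log\frac1{P(B)}\le M\lambda.$$
Lemma~\ref{lem:key} yields
\begin{align*}
\E\Big(\mathbf 1_G(\xi)\sum_ic_R(\xi_i,\zeta_i)\Big)
&\le\sum_i\E\big(\mathbf 1_{Z_{i-1}(\xi)\ge1/D}\,T_R(Q_i,\mu_i)\big)\\
&\le\frac{M+1/8}{8(M+1)}+\frac18+\frac18\le\frac38.
\end{align*}
By \eqref{eq:dist}, the event $d(\xi,\zeta)\ge R$ has probability at most $3/8+1/16<1/2$. Since $\xi\in B$ almost surely and $\zeta\in A$ with probability at least $1/2$, the claim follows.

In general we split the indices into $k\le16M+1$ blocks. Each index with $a_i>1/16$ forms a block. The other indices are grouped so that the sum of the $a_i$ over each block lies in $(1/16,1/8]$, except for at most one block with a smaller sum. The concentration function of each block is at most $\eps$ at $R$. For the groups this is the claim above, whose proof used only the bounds on $\sum a_i$ and $\sum b_{\mu_i}$. For a single index, if $\mu_i(A)\ge1/2$ then $S=(A_r)^c$ satisfies $S_r\subset A^c$, so $\mu_i(S)\le J(r)$.

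Let $P(A)\ge1/2$ and $F_k=d(\cdot,A)$. Define $F_{j-1}$ as the smallest median of $F_j$ with respect to the $j$-th block. It is a $1$-Lipschitz function of the first $j-1$ blocks, and each of the events $\pm(F_j-F_{j-1})\ge R$ has probability at most $\eps$. So each of the events $\pm(F_k-F_0)\ge kR$ has probability at most $k\eps$. If $k\eps<1/2$, this forces the constant $F_0$ to be less than $kR$, and then $P(F_k\ge2kR)\le k\eps$. Thus $\alpha(2kR)\le k\eps$, which is also true if $k\eps\ge1/2$.
\end{proof}

\begin{corollary}\label{cor:main}
There is an absolute constant $C\ge1$ such that, for every product space and every $r>0$,
$$C^{-1}\alpha(Cr)\le\Psi(r)\le6\,\alpha^*(r)\le6\,\alpha(r).$$
\end{corollary}

\begin{proof}
Apply Theorem~\ref{th:up} with $M=18$ and let $\lambda$ increase to $\Lambda(r)$. The second inequality follows from Theorem~\ref{th:low}.
\end{proof}

\section{Isoperimetric inequalities}
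For very heavy tails, a constant factor in the probability can correspond to an arbitrarily large factor in the radius. So Corollary~\ref{cor:main} does not yet compare $h$ and $h^*$ at the same level. To do so we remove the part of each factor where the measure decays slowly. Half-spaces account exactly for this part, and on what remains a constant factor can be absorbed.

\begin{theorem}\label{th:iso}
There are absolute constants $C,\eps_0>0$ such that in every product space, $\alpha^*(r)\le\eps_0$ implies $\alpha(Cr)\le\alpha^*(r)$. In particular
$$h^*(\eps)\le h(\eps)\le C\,h^*(\eps),\qquad0<\eps\le\eps_0.$$
\end{theorem}

\begin{proof}
Let $\eps=\alpha^*(r)\le\eps_0$. Let $C_1$ be the constant of Corollary~\ref{cor:main} and $R=2C_1r$. We take $\eps_0\le1/8$ small enough to ensure $J(r)\le1/16$ and $\alpha(R/2)\le1/8$. Then
\begin{equation}\label{eq:rough}
P(A)\ge1/4\ \Longrightarrow\ P(A_R)\ge7/8.
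\end{equation}
Indeed, the complement of $A_{R/2}$ is at distance at least $R/2$ from $A$, so its measure is less than $1/2$, and we may enlarge $A_{R/2}$ once more.

Let $\mathcal F_i$ be the family of sets $S\subset X_i$ with $\mu_i(S_r)\le\min(1/2,2\mu_i(S))$. It contains $\emptyset$ and is stable under increasing countable unions. By exhaustion, there is $S_i\in\mathcal F_i$ which is contained in no member of $\mathcal F_i$ of larger measure. Lemma~\ref{lem:J} gives
$$\sum\mu_i(S_i)\le1/16,\qquad\sum\mu_i((S_i)_r)\le1/8.$$
Let $\mu_i'=\mu_i(\cdot|S_i^c)$, $E=\prod S_i^c$ and $P'=\bigotimes\mu'_i=P(\cdot|E)$. Quantities relative to $P'$ carry a prime. Since $P(E)\ge15/16$, \eqref{eq:rough} implies
\begin{equation}\label{eq:rough2}
\max(P(A),P'(A))\ge1/2\ \Longrightarrow\ P'(A_R)\ge3/4.
\end{equation}

The new factors have a doubling property:
\begin{equation}\label{eq:doub}
\mu_i'(S_r)\le1/4\ \Longrightarrow\ \mu'_i(S_r)\ge2\mu_i'(S).
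\end{equation}
To check it we may assume that $\mu_i(S\setminus S_i)>0$. Then $W=S\cup S_i$ is not in $\mathcal F_i$, although $\mu_i(W_r)\le\mu_i(S_r\setminus S_i)+\mu_i((S_i)_r)\le3/8$. Therefore
$$2\mu_i(S\setminus S_i)+2\mu_i(S_i)<\mu_i(W_r)\le\mu_i(S_r\setminus S_i)+2\mu_i(S_i),$$
which gives \eqref{eq:doub}.

Define $\eps'\le\eps$ by $1-\eps=P(E)(1-\eps')$. Let $A$ be a half-space with $P'(A)\ge3/4$. The half-space $A\cap\prod((S_i)_r)^c$ has $P$-measure at least $\frac34\cdot\frac{15}{16}-\frac18>\frac12$, and its $r$-enlargement lies in $A_r\cap E$. So $P(A_r\cap E)\ge1-\eps$. In other words,
\begin{equation}\label{eq:half}
A\text{ half-space},\ P'(A)\ge3/4\ \Longrightarrow\ P'(A_r)\ge1-\eps'.
\end{equation}
The choice $A=X$ shows that $\eps'\ge0$.

We now estimate $\Lambda'$ and $J'$. Apply Theorem~\ref{th:low} to $P'$ with radius $2R$ and any $\lambda>\Lambda'(2R)$. By \eqref{eq:rough2}, $P'(\tilde A)\ge3/4$. As $d(\tilde A,B)\ge r$, \eqref{eq:half} gives $P'(B)\le\eps'$. Thus
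$$e^{-18\Lambda'(2R)}\le4\eps'.$$
Next let $j\ge1$ be an integer, $r_j=2R+(j+1)r$, and consider sets $V_i$ with $\sum\mu_i'((V_i)_{r_j})\le1/2$. The set $\prod((V_i)_{r_j})^c$ has $P'$-measure at least $1/2$. Its $R$-enlargement lies in the half-space $\prod((V_i)_{(j+1)r})^c$, whose $r$-enlargement lies in $\prod((V_i)_{jr})^c$. By \eqref{eq:rough2} and \eqref{eq:half}, the last set has $P'$-measure at least $1-\eps'$. Hence
$$\sum\mu_i'((V_i)_{jr})\le-\log(1-\eps')\le2\eps'\le1/4.$$
Using \eqref{eq:doub} $j$ times, we obtain $J'(r_j)\le2^{1-j}\eps'$.

Theorem~\ref{th:up} with $M=36$ now gives
$$\alpha'(C_{36}r_j)\le C_{36}\big(2^{1-j}\eps'+16(\eps')^2\big)\le\eps',$$
provided $\eps_0\le1/(32C_{36})$ and $j$ is fixed with $2^j\ge4C_{36}$. If $P(A)\ge1/2$, then $P'(A_R)\ge1/2$ by \eqref{eq:rough2}. Therefore $P(A_{R+C_{36}r_j})\ge P(E)(1-\eps')=1-\eps$.
\end{proof}

\begin{remark}
The theorem fails with $\eps_0=2/5$, whatever $C$ is. Take two copies of $\{0,1\}$ with $\mu_i(\{1\})=2/5$, and $r\le1$, so that $A_r=A$. The set $\{x_1=x_2\}$ has measure $13/25$ and is not a half-space. Every other set of measure at least $1/2$ has measure at least $3/5$. Hence $\alpha(r)=12/25$ and $\alpha^*(r)=2/5$ for all $r\le1$.
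\end{remark}

\section{Concentration of measure on the real line}
In this section $P=\mu^n$, where $\mu$ is any probability measure on $\R$, and we write $h_n$ for $h$. We make Corollary~\ref{cor:main} explicit. As in the dimension free criteria of \cite{bh,goz12}, the relevant object is the monotone map which sends the measure $d\eta=\frac12e^{-|x|}dx$ to $\mu$.

Let $q$ be the quantile function of $\mu$. Set $U(x)=U^+(x)=q\big(\eta((-\infty,x])\big)$ and $U^-(x)=-U(-x)$. Let $\theta(s)=\min(|s|,s^2)$, and for integers $k\ge0$ and $s\ge0$ put
$$\omega_k^\pm(s)=\int_{k-1}^k\big(U^\pm(x+s)-U^\pm(x)\big)^p\,dx.$$
Given $n\ge1$ and $t\ge1$, call a non-negative sequence $(s_0,\dots,s_N)$ \emph{admissible} if
$$0\le N\le\log n\qquad\text{and}\qquad\sum_{k=0}^Ne^{N-k}\theta(s_k)\le t.$$
This forces $s_k\le t$. Taking the supremum over both signs and all admissible sequences, define
$$\rho_n(t)=\sup\Big(\sum_{k=0}^Ne^{N-k}\,\omega_k^\pm(s_k)\Big)^{1/p}.$$

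\begin{theorem}\label{th:line}
There is $C$, depending only on $p$, such that for all $\mu$, $n\ge1$, $t\ge1$ and $r>0$,
$$r>C\rho_n(t)\ \Longrightarrow\ \alpha(r)\le Ce^{-t},\qquad
r<\rho_n(t)/C\ \Longrightarrow\ \alpha(r)\ge e^{-t}/C.$$
Consequently, for $t\ge C+1$,
$$C^{-1}\rho_n(t-C)\le h_n(e^{-t})\le C\rho_n(t+C).$$
\end{theorem}

\begin{proof}
Write $\rho=\rho_n(t)$ and $\omega_k=\omega_k^+$. We use a computation from Talagrand's proof of the transport inequality for $\eta$ \cite{tal96}. Let $\phi$ be bounded and Lipschitz, with $1+\phi'$ bounded below by a positive constant. Let $\eta_\phi$ be the image of $\eta$ by $x\mapsto x+\phi(x)$. A change of variables and the identity $\int\phi'\,d\eta=\int\sgn(x)\phi\,d\eta$ give
\begin{equation}\label{eq:ent}
H(\eta_\phi|\eta)=\int\big(|x+\phi|-|x|-\sgn(x)\phi\big)d\eta+\int\big(\phi'-\log(1+\phi')\big)d\eta.
\end{equation}
The first integrand is non-negative. The second is at least $\theta(\phi')/4$, and it is at most $\theta(\phi')$ where $\phi'\ge0$.

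\medskip\noindent\emph{Upper bound.} Let $r>\rho$. We may assume that $\ell=t-2\ge1$.

We start with $J$. The sequence $(0,\dots,0,t)$ shows that $U^\pm(N-1+t)-U^\pm(N)\le\rho$ for integers $0\le N\le\log n$. Hence $U^\pm(x+\ell)-U^\pm(x)\le\rho$ for $0\le x\le\log n$. Let $\mu(S_{2r})\le1/2$ and $U(y)\in S$. Then $|y|>\ell$, since otherwise $S_{2r}$ would contain $U([-\ell,\ell])$ and have measure at least $1-1/e$. If $|y|\le\ell+\log n$, then $U$ maps the interval between $y$ and $y-\ell\sgn(y)$ into $S_{2r}$, so $\mu(S_{2r})\ge e^{\ell-|y|}/4$. In all cases
$$e^{-|y|}\le e^{-\ell}\big(4\mu(S_{2r})+1/n\big).$$
As $e^{-|y|}$ is uniformly distributed under $\eta$, the right-hand side bounds $\mu(S)$. Summing over $n$ such sets gives $J(2r)\le3e^{2-t}$.

We turn to \eqref{eq:T}. Let $\nu$ have bounded density with respect to $\mu$, let $\bar\nu=(\nu+3\mu)/4$ and $H=H(\bar\nu|\mu)\le H(\nu|\mu)$. Since $T_r^{1/p}$ is a distance and $T_r(\nu,\bar\nu)\le\frac34T_r(\nu,\mu)$,
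\begin{equation}\label{eq:mix}
T_r(\nu,\mu)\le\big(1-(3/4)^{1/p}\big)^{-p}\,T_r(\bar\nu,\mu).
\end{equation}
The density $\frac{d\bar\nu}{d\mu}\circ U$ is bounded and at least $3/4$. So the measure having this density with respect to $\eta$ is of the form $\eta_\phi$, with $\phi$ as above. Its entropy is $H$ and its image by $U$ is $\bar\nu$. For $x\ge0$,
$$\eta([x+\phi(x),\infty))\le\tfrac43\,\eta([x,\infty))\le\eta([x-1,\infty)),$$
so $\phi(x)\ge-1$. Symmetrically $\phi(x)\le1$ for $x\le0$.

Let $v_0=|\phi(0)|\le1$ and $v_j=\int_{j-1}^j|\phi'|$ for $j\ge1$. Since $\phi(0)$ is the median of $\eta_\phi$, Pinsker's inequality gives $v_0/(2e)\le\sqrt{H/2}$. The convex function $s^2/(1+|s|)$ lies between $\theta/2$ and $\theta$. So Jensen's inequality and \eqref{eq:ent} give $\sum_{j\ge1}e^{-j}\theta(v_j)\le16H$. For $k\ge1$ let $s_k=\sup_{[k-1,k]}|\phi|\le v_0+\dots+v_k$. As $\sqrt\theta$ is subadditive on $\R^+$,
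$$\sqrt{e^{-k}\theta(s_k)}\le\sum_{j=0}^ke^{-(k-j)/2}\sqrt{e^{-j}\theta(v_j)}.$$
By Young's convolution inequality, $\sum_{k\ge1}e^{-k}\theta(s_k)\le C_0H$ with $C_0$ absolute.

If $eC_0H>t$, then $T_r(\bar\nu,\mu)\le1\le eC_0H/t$. Otherwise let $N\le\log n$ be the largest integer with $e^{N+1}C_0H\le t$. Both $(0,s_1,\dots,s_N)$ and $(s_1,\dots,s_N,0)$ are admissible. On $[k-1,k]$ we have $-\min(1,s_k)\le\phi\le s_k$, and thus
$$\int_{k-1}^k|U(x+\phi(x))-U(x)|^p\,dx\le2\omega_k(s_k)+\omega_{k-1}(s_k).$$
It follows that $\int_0^N|U(x+\phi(x))-U(x)|^pd\eta\le\frac{3e}2e^{-N}\rho^p$. The same bound holds on $[-N,0]$, using $U^-$. The set $\{|x|>N\}$ has mass $e^{-N}$ and the cost is at most $1$ there. Altogether
$$T_r(\bar\nu,\mu)\le10e^{-N}\le10\max\big(e/n,\,e^2C_0H/t\big).$$
With \eqref{eq:mix}, this shows that $n\,a_\mu(r,t/M)\le M$ for some $M\ge1$ depending only on $p$. Theorem~\ref{th:up}, at radius $2r$, gives $\alpha(2C_Mr)\le C_M(3e^2+1)e^{-t}$.

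\medskip\noindent\emph{Lower bound.} Assume that $\alpha(r)\le e^{-200-t}$. We show that $\rho\le Cr$. Theorem~\ref{th:low} gives $J(r)<e^{-t}/4$ and $\Lambda(r)>10+t/18$. So for every $\nu$,
\begin{equation}\label{eq:Tline}
T_r(\nu,\mu)\le\frac{H(\nu|\mu)}{10+t/18}+\frac8n.
\end{equation}
Suppose that $U(x+t)-U(x)\ge r$ for some $x\in[0,\log n]$. Taking $S_i=[U(x+t),\infty)$ for $\lfloor e^x\rfloor$ indices would give $J(r)\ge e^{-t}/4$, which is false. The same applies to $U^-$. Hence
\begin{equation}\label{eq:jump}
U(x+s)-U(x)\le2r\qquad\text{for }-1\le x\le\log n,\ 0\le s\le t.
\end{equation}

Denote by $q_\nu$ the quantile function of $\nu$. If $T_r(\nu,\mu)\le\tau<1$, then
\begin{equation}\label{eq:quant}
\int_0^{1-\tau}\big(q_\nu(u)-q(u+\tau)\big)_+^p\,du\le\tau r^p.
\end{equation}
Indeed, remove from an optimal coupling the pairs at distance at least $r$. Their mass is at most $\tau$. On $(0,1-\tau)$, the quantile functions of the remaining marginals are respectively at least $q_\nu(u)$ and at most $q(u+\tau)$. Then \eqref{eq:quant} follows from the optimality of the monotone coupling for the cost $|x-y|^p$.

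Let $(s_0,\dots,s_N)$ be admissible. By reflection it is enough to treat the sign $+$. Set $\tau=350e^{-N}$. We claim that
\begin{equation}\label{eq:claim}
\sum_{k=0}^N\int_{k-1}^k\big(U(x+s_k)-U(x)\big)^p\,d\eta\le5\tau(2r)^p.
\end{equation}
This will finish the proof, as the density of $\eta$ is at least $e^{-k-1}/2$ on $[k-1,k]$.

If $\tau\ge1/4$, the claim follows from \eqref{eq:jump}. Otherwise let
$$\phi(x)=\sum_{k=0}^Ns_k\min\big(1,(x-k+2)_+\big),$$
so that $\phi\ge s_k$ on $[k-1,k]$. The first integral in \eqref{eq:ent} is at most $\int_{-2}^0(x+s_0+s_1)_+dx\le4\theta(s_0)+4\theta(s_1)$. The second is at most $\sum e^{2-k}\theta(s_k)$. So the image $\nu_1$ of $\eta_\phi$ by $U$ satisfies $H(\nu_1|\mu)\le19te^{-N}$, and $T_r(\nu_1,\mu)\le\tau$ by \eqref{eq:Tline}.

Let $\nu_2$ be the image by $q$ of the measure with density $\mathbf 1_{(2\tau,1)}+\mathbf 1_{(1-2\tau,1)}$ on $(0,1)$. Then $H(\nu_2|\mu)\le3\tau$, so $T_r(\nu_2,\mu)\le\tau$ as well. Moreover $q_{\nu_2}(u)=q(u+2\tau)$ for $u<1-4\tau$. Applying \eqref{eq:quant} to $\nu_1$ and $\nu_2$ and using Minkowski's inequality, we get
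$$\int_\tau^{1-3\tau}\big(q_{\nu_1}(u)-q(u)\big)_+^p\,du\le\tau(2r)^p.$$
At $u=\eta((-\infty,x])$ the integrand equals $(U(x+\phi(x))-U(x))^p$ almost everywhere. The remaining values of $u$ have measure $4\tau$, and for these we use \eqref{eq:jump}. This proves \eqref{eq:claim}.
\end{proof}

\section{Power laws and bounded variables}
We now compute $\rho_n$ for the Euclidean distance, $p=2$. In the first three examples, $\asymp$ denotes equality up to factors which depend only on the parameter of the law, and $\eps$ is smaller than an absolute constant. With $N=\lfloor\log n\rfloor$, the definition gives
\begin{equation}\label{eq:easy}
\max_\pm\omega_N^\pm(t)\le\rho_n(t)^2\le t\,\sup\big\{\omega_k^\pm(s)/\theta(s);\ k\le N,\ 0<s\le t\big\}.
\end{equation}

\begin{example}
For $dm_\gamma=\frac\gamma2(1+|x|)^{-1-\gamma}dx$, $\gamma>0$, both maps $U^\pm$ equal $U_\gamma(x)=\sgn(x)(e^{|x|/\gamma}-1)$. Thus $\omega_k^\pm(s)\asymp e^{2k/\gamma}(e^{s/\gamma}-1)^2$, and \eqref{eq:easy} gives $\rho_n(t)\asymp(ne^t)^{1/\gamma}$. Hence $\alpha(un^{1/\gamma})\asymp u^{-\gamma}$ for $u\ge1$, whereas the bound in \cite{bcr} is $(\log u/u)^\gamma$. For this particular law, the upper estimate can also be obtained by integrating the isoperimetric inequality of \cite{cggr}.
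\end{example}

\begin{example}
For the density proportional to $e^{-|x|^\kappa}$, $0<\kappa<1$, one has $U'(x)\asymp(1+|x|)^{1/\kappa-1}$. So $\omega_k^\pm(s)\asymp s^2(1+k+s)^{2/\kappa-2}$, and \eqref{eq:easy} leads to
$$h_n(\eps)\asymp\log(1/\eps)\,\big(\log(n/\eps)\big)^{1/\kappa-1}.$$
Here the bound of \cite{bcr} has the right order in both $n$ and $\eps$.
\end{example}

\begin{example}
Let $\mu$ be any measure which gives the same mass as $m_\gamma$ to every interval $[j,j+1)$, $j\in\mathbb Z$. Then $|U^\pm-U_\gamma|\le1$. For $s\le1$, the increment $U^\pm(x+s)-U^\pm(x)$ is at most $2+C_\gamma se^{k/\gamma}$ on $[k-1,k]$. Its integral there is at most $s(U^\pm(k+1)-U^\pm(k-1))\le C_\gamma se^{k/\gamma}$. For $s\ge1$ the increment is at most a constant times that of $U_\gamma$. Therefore
$$\omega_k^\pm(s)\le C_\gamma\big(e^{2k/\gamma}(e^{s/\gamma}-1)^2+e^{k/\gamma}\min(s,1)\big).$$
The first term was treated in Example~1. By the Cauchy--Schwarz inequality, the second contributes to $\rho_n(t)^2$ at most a constant times
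$$\sqrt t\,\Big(\sum_{k\le N}e^{N-k+2k/\gamma}\Big)^{1/2}\le C_\gamma\sqrt t\,\big(\sqrt n+n^{2/\gamma}\big).$$
We obtain
\begin{equation}\label{eq:zipf}
h_n(\eps)\le C_\gamma\Big((n/\eps)^{1/\gamma}+\big(n\log(1/\eps)\big)^{1/4}\Big).
\end{equation}
This class contains continuous positive densities with arbitrarily deep wells. By \cite[Theorem 3]{bcr}, their weak Poincar\'e rates $\beta$ can blow up arbitrarily fast at $0$. So the gain over the bound of \cite{bcr} can grow arbitrarily fast with $n$.

When $\mu$ is carried by $\mathbb Z$, \eqref{eq:zipf} can be reversed. Indeed $U$ jumps by $1$ at $0$, so $\omega_0^+(s)\ge s$ for $s\le1$. In particular $\rho_n(t)\ge1$, which together with \eqref{eq:easy} and $|U-U_\gamma|\le1$ gives $\rho_n(t)\ge c_\gamma(ne^t)^{1/\gamma}$. If $t\le e^N$, the choice $s_0=\sqrt{te^{-N}}$ gives $\rho_n(t)^2\ge\sqrt{te^N}$. If $t>e^N$, then $(nt)^{1/4}\le C_\gamma e^{t/\gamma}$. Thus for discrete power laws the growth in $n$ changes its nature at $\gamma=4$.
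\end{example}

\begin{example}
Let $\mu$ be any probability measure on $[0,1]$. Let $L\ge1$ be an integer and let $(s_0,\dots,s_N)$ be admissible for $t=L$. Cutting an increment into $L$ equal steps gives
$$\omega_k^\pm(s_k)\le L^2\sum_{j=0}^L\omega_{k+j}^\pm(s_k/L).$$
For each $j$, the sequence $(s_k/L)_{k\le N-L}$, shifted by $j$ and padded with zeros, is admissible for $t=1$. The terms with $k>N-L$ contribute at most $Le^L$. Hence
$$\rho_n(L)^2\le L^2(L+1)e^L\rho_n(1)^2+Le^L.$$
By Theorem~\ref{th:line}, for every $\eps$ below an absolute constant, $1+h_n(\eps)$ is comparable to $1+\rho_n(1)$, with constants that depend on $\eps$ but not on $\mu$ or $n$. The observable diameter of $([0,1]^n,\mu^n)$ at level $\eps$ lies between $h_n(\eps)$ and $2h_n(\eps/2)$. So at these levels, the problem recalled in \cite{shioya} is answered for every density, and also for singular measures.
\end{example}

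\begin{thebibliography}{99}

\bibitem{abs}
N.~Alon, R.~Boppana, and J.~Spencer.
\newblock An asymptotic isoperimetric inequality.
\newblock {\em Geom. Funct. Anal.}, 8:411--436, 1998.

\bibitem{austin}
T.~Austin.
\newblock Measure concentration and the weak Pinsker property.
\newblock {\em Publ. Math. IH\'ES}, 128:1--119, 2018.

\bibitem{bcr}
F.~Barthe, P.~Cattiaux, and C.~Roberto.
\newblock Concentration for independent random variables with heavy tails.
\newblock {\em Appl. Math. Res. Express}, 2005(2):39--60. arXiv:math/0505492.

\bibitem{beek}
P.~van Beek.
\newblock An application of Fourier methods to the problem of sharpening the Berry--Esseen inequality.
\newblock {\em Z. Wahrsch. Verw. Gebiete}, 23:187--196, 1972.

\bibitem{bg}
S.~G. Bobkov and F.~G\"otze.
\newblock Exponential integrability and transportation cost related to logarithmic Sobolev inequalities.
\newblock {\em J. Funct. Anal.}, 163:1--28, 1999.

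\bibitem{bh}
S.~G. Bobkov and C.~Houdr\'e.
\newblock Weak dimension-free concentration of measure.
\newblock {\em Bernoulli}, 6(4):621--632, 2000.

\bibitem{cggr}
P.~Cattiaux, N.~Gozlan, A.~Guillin, and C.~Roberto.
\newblock Functional inequalities for heavy tailed distributions and application to isoperimetry.
\newblock {\em Electron. J. Probab.}, 15:346--385, 2010.

\bibitem{feng}
S.~Feng.
\newblock Variance bounds in product measures without exponential tails.
\newblock arXiv:2601.15450, 2026.

\bibitem{goz09}
N.~Gozlan.
\newblock A characterization of dimension free concentration in terms of transportation inequalities.
\newblock {\em Ann. Probab.}, 37:2480--2498, 2009.

\bibitem{goz12}
N.~Gozlan.
\newblock Transport-entropy inequalities on the line.
\newblock {\em Electron. J. Probab.}, 17, no.~49, 2012.

\bibitem{grs}
N.~Gozlan, C.~Roberto, and P.-M. Samson.
\newblock From dimension free concentration to the Poincar\'e inequality.
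\newblock {\em Calc. Var. Partial Differential Equations}, 52:899--925, 2015.

\bibitem{hms}
P.~Hitczenko and S.~Montgomery-Smith.
\newblock Measuring the magnitude of sums of independent random variables.
\newblock {\em Ann. Probab.}, 29:447--466, 2001.

\bibitem{marton}
K.~Marton.
\newblock A simple proof of the blowing-up lemma.
\newblock {\em IEEE Trans. Inform. Theory}, 32:445--446, 1986.

\bibitem{os}
R.~Ozawa and T.~Shioya.
\newblock Estimate of observable diameter of $l_p$-product spaces.
\newblock {\em Manuscripta Math.}, 147:501--509, 2015.

\bibitem{rw}
M.~R\"ockner and F.-Y. Wang.
\newblock Weak Poincar\'e inequalities and $L^2$-convergence rates of Markov semigroups.
\newblock {\em J. Funct. Anal.}, 185:564--603, 2001.

\bibitem{shioya}
T.~Shioya.
\newblock Observable diameter of product measures with a power-type interior zero.
\newblock arXiv:2610.35889, 2026.

\bibitem{tal91}
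M.~Talagrand.
\newblock A new isoperimetric inequality and the concentration of measure phenomenon.
\newblock In {\em Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1469, pages 94--124. Springer, 1991.

\bibitem{tal96}
M.~Talagrand.
\newblock Transportation cost for Gaussian and other product measures.
\newblock {\em Geom. Funct. Anal.}, 6:587--600, 1996.

\bibitem{vil03}
C.~Villani.
\newblock {\em Topics in optimal transportation}.
\newblock American Mathematical Society, 2003.

\bibitem{vil09}
C.~Villani.
\newblock {\em Optimal transport, old and new}.
\newblock Springer, 2009.

\bibitem{yu}
L.~Yu.
\newblock Exact exponents for concentration and isoperimetry in product Polish spaces.
\newblock arXiv:2205.07596, 2022.

\end{thebibliography}

\end{document}
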